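\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\SL{\operatorname{SL}}
\def\PSL{\operatorname{PSL}}
\def\SO{\operatorname{SO}}
\def\Sym{\operatorname{Sym}}
\def\Aut{\operatorname{Aut}}
\def\Acal{\mathcal A}
\def\Bcal{\mathcal B}
\def\g{\mathfrak g}
\def\so{\mathfrak{so}}
\def\vv{\mathfrak v}

\begin{document}
\title{Hyperbolic manifolds with no flexible finite cover.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there are closed hyperbolic $3$-manifolds, among them the Weeks manifold, for which no finite cover admits a projective or conformal deformation of the hyperbolic structure. In infinitely many commensurability classes there are such manifolds that also carry a non-hyperbolic strictly convex projective structure, so the moduli space of every finite cover is disconnected. By contrast, every orientable cusped hyperbolic $3$-manifold deforms through properly convex structures of finite volume.
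\end{abstract}
\maketitle

One of the basic problems about convex projective manifolds is to decide which hyperbolic manifolds {\em flex}, meaning that the hyperbolic structure can be deformed non-trivially as a real projective structure. A closed manifold with an embedded two-sided totally geodesic hypersurface flexes by bending \cite{JM}. Cooper, Long \& Thistlethwaite \cite{CLTh1,CLTh2} found other flexible closed $3$-manifolds, and observed that they are rare in the census. Many properties that are rare for small $3$-manifolds always hold in a finite cover \cite{Agol}, which raises the question whether every closed hyperbolic $3$-manifold has a finite cover that flexes. There is a parallel question for conformal deformations; see \cite{Kap1,BS,Mon} for background.

We show that the answer to both questions is no. We also show that rigidity in all finite covers is compatible with the existence of other convex structures, see Theorem \ref{main}. The rigidity theorems of \cite{Kap1,Sca,HP} concern Dehn fillings, and do not control all the finite covers of any one of them.

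The infinitesimal deformations of a closed hyperbolic $3$-manifold with holonomy $\rho$ are cohomology classes with coefficients in $\Sym^2\rho\otimes\Sym^2\bar\rho$. The classical vanishing theorems fail for this module because its two factors are complex conjugates. However, an automorphism of the field $\C$ does not change the dimension of cohomology, and it may fix $\rho$ while making $\bar\rho$ unitary. The vanishing theorems then apply to all finite covers at once. For arithmetic groups this interplay of $\Aut(\C)$ with unitarity is familiar as the purity of cohomological weights \cite{Clo}, and the idea is borrowed from there. To produce non-arithmetic examples we compute Galois groups attached to orbifold Dehn fillings.

The situation for cusped manifolds is the opposite. Cooper \& Long \cite{CL} used their version of the Epstein-Penner construction to realize deformations of the holonomy by projective structures with radial ends, and a criterion for convexity is given in \cite{CLT}. Convex deformations have been found in examples \cite{Bal1,BC}, by bending \cite{BM}, and under a cohomological hypothesis \cite{BDL,Bal2}. We use the Borsuk-Ulam theorem to show that in dimension $3$ they always exist, and can be taken to have finite volume.

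A {\em properly convex manifold} is a quotient $\Omega/\Gamma$, where $\Omega$ is a bounded convex open set in an affine patch of $\R P^n$ and $\Gamma$ is a discrete group of projective transformations acting freely on $\Omega$. It is {\em strictly convex} if $\partial\Omega$ contains no segment. For closed manifolds this is automatic when $\Gamma$ is word hyperbolic \cite{Ben}. Volume refers to the Hilbert metric. We write $\Bcal(N)$ for the space of marked properly convex structures on $N$. All manifolds are connected and orientable.

\begin{theorem}\label{main}
There are closed hyperbolic $3$-manifolds $N$, in infinitely many commensurability classes, with the following property. For every finite cover $N'$ of $N$, the hyperbolic structure is an isolated point of $\Bcal(N')$, and is not the only point.
\end{theorem}

Thus there are strictly convex structures on closed hyperbolic $3$-manifolds that cannot be deformed to the hyperbolic one in any finite cover. The rigidity comes from the next criterion, in which automorphisms of $\C$ act on matrices entry by entry.

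\begin{theorem}\label{criterion}
Suppose $\rho:\Gamma\to\PSL(2,\C)$ is the inclusion of a cocompact lattice. Suppose there is $\sigma\in\Aut(\C)$ such that $\sigma\rho$ is conjugate to $\rho$, and $\sigma\bar\rho$ is conjugate into $\operatorname{PSU}(2)$.

Then $H^1(\Gamma';E)=0$ for every lattice $\Gamma'$ commensurable with $\Gamma$ and every finite dimensional continuous representation $E$ of $\PSL(2,\C)$ with no non-zero invariant vector. In particular $\Gamma'$ is locally rigid in each of $\SL(4,\R)$, $\SO(4,1)$, $\SO(3,2)$ and $\operatorname{SU}(3,1)$.
\end{theorem}

\begin{corollary}\label{arithmetic}
Suppose $N$ is a closed arithmetic hyperbolic $3$-manifold whose invariant trace field is not preserved by complex conjugation. Then no finite cover of $N$ has a non-trivial projective or conformal deformation of its hyperbolic structure, even infinitesimally.
\end{corollary}

This applies whenever the field has odd degree. An example is the Weeks manifold, whose field is cubic \cite{MR}. There is also an analogue in dimension $7$.

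\begin{theorem}\label{triality}
Every closed arithmetic hyperbolic $7$-manifold of trialitarian type is infinitesimally rigid in $\SL(8,\R)$ and in $\SO(8,1)$.
\end{theorem}

This class of manifolds, for which see \cite{BeC}, is closed under finite covers. No congruence condition is assumed in \ref{arithmetic} or \ref{triality}.

A {\em generalized cusp} is a properly convex manifold $B\cong\partial B\times[0,\infty)$ with compact, strictly convex boundary and virtually nilpotent fundamental group \cite{CLT}. In dimension $3$ it has {\em type $0$} if its holonomy is that of a hyperbolic cusp. It has {\em type $1$} if its holonomy is conjugate to a lattice in the group $\R^2$ of affine maps that acts simply transitively on the surface $x_3=x_1^2/2-\log x_2$.

\begin{theorem}\label{cusped}
Suppose $M$ is a finite volume hyperbolic $3$-manifold with $k\ge1$ cusps. Then the holonomies of finite volume properly convex structures on $M$, whose ends are generalized cusps of type $0$ or $1$, contain a subanalytic set of conjugacy classes that has dimension at least $k$ at the hyperbolic holonomy. In particular $M$ flexes.
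\end{theorem}

Following \cite{HP}, we say $M$ is {\em rigid rel boundary} if the restriction map $H^1(M;\mathfrak{sl}_4\R)\to H^1(\partial M;\mathfrak{sl}_4\R)$ is injective. Here and below we also write $M$ for the compact core. If $M$ has one cusp, fix a basis of $H_1(\partial M)$ and let $M(p,q)$ be the orbifold obtained by Dehn filling, in which the core circle has order $\gcd(p,q)$. The {\em cusp field} is the field generated by the modulus of the cusp torus. The non-hyperbolic structures in \ref{main} are supplied by:

\begin{theorem}\label{filling}
Suppose $M$ is a one-cusped hyperbolic $3$-manifold that is rigid rel boundary, and whose cusp field is not $\Q(\sqrt{-3})$. Then there is a non-empty open cone in $\R^2$ such that, for all but finitely many integer points $(p,q)$ in the cone, $M(p,q)$ has a strictly convex projective structure that is not hyperbolic in any finite cover.
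\end{theorem}

Ballas, Danciger, Lee and Marquis have announced in lectures that convex projective Dehn filling gives many closed hyperbolic $3$-manifolds a second convex structure, not obtained by deformation. The idea of producing such structures by filling is theirs. We know of no written account, and prove the statement we need. The non-degeneracy required in the proof is obtained from a transcendence argument.

\medskip
We begin with rigidity. The following is standard, and we recall the reason since the factor $U$ is essential here.

\begin{lemma}\label{vanish}
Suppose $\Lambda$ is a cocompact lattice in a connected semisimple linear Lie group $H$, and $U$ is a finite dimensional unitary representation of $\Lambda$. Suppose $E$ is an irreducible finite dimensional complex representation of $H$ with $\bar E\not\cong E^*$. Then $H^*(\Lambda;E\otimes U)=0$.
\end{lemma}
\begin{proof}
By Matsushima's formula \cite[VII.3]{BW} this cohomology is a sum of groups $H^*(\mathfrak h,K;\pi\otimes E)$, where $\pi$ runs over the irreducible summands of the unitary representation induced from $U$. If one of these is non-zero then $\pi$ has the infinitesimal character of $E^*$, by Wigner's lemma. Since $\pi$ is isomorphic to its conjugate dual, it also has the infinitesimal character of $\bar E$. Hence $\bar E\cong E^*$; compare \cite[II.6.12]{BW}.
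\end{proof}

If $r$ is a complex matrix representation of a group $\Lambda$ and $\sigma\in\Aut(\C)$, then applying $\sigma$ to cochains gives a semilinear bijection
\begin{equation}\label{galois}
H^*(\Lambda;r)\longrightarrow H^*(\Lambda;\sigma r).
\end{equation}
We also use that, in characteristic zero, restriction to a subgroup of finite index is injective on cohomology.

\begin{proof}[Proof of \ref{criterion}]
Let $\Lambda$ be the pre-image of $\Gamma\cap\Gamma'$ in $\SL(2,\C)$. The irreducible complex representations of the real Lie group $\SL(2,\C)$ are
$$E_{a,b}(\gamma)=\Sym^a(\gamma)\otimes\Sym^b(\bar\gamma).$$
It suffices to show $H^1(\Lambda;E_{a,b})=0$ when $(a,b)\ne(0,0)$. The conjugate dual of $E_{a,b}$ is $E_{b,a}$, so if $a\ne b$ this follows from \ref{vanish}.

Suppose $a=b>0$. By hypothesis $\gamma\mapsto\sigma(\gamma)$ is conjugate to $\gamma\mapsto\epsilon(\gamma)\gamma$ for some character $\epsilon:\Lambda\to\{\pm1\}$, and $\gamma\mapsto\sigma(\bar\gamma)$ is conjugate into $\operatorname{SU}(2)$. So, as representations of $\Lambda$,
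$$\sigma E_{a,a}\cong E_{a,0}\otimes U,\qquad U(\gamma)=\epsilon(\gamma)^a\,\Sym^a(\sigma\bar\gamma),$$
and $U$ is unitary. The cohomology vanishes by \ref{vanish} and (\ref{galois}).

The complexified Lie algebra of each of the four groups is $E_{2,0}\oplus E_{0,2}\oplus E_{2,2}$ or $E_{2,0}\oplus E_{0,2}\oplus E_{1,1}$. Local rigidity now follows from Weil's criterion \cite{Weil}.
\end{proof}

\begin{proof}[Proof of \ref{arithmetic}]
The invariant trace field $F\subset\C$ has exactly one complex place, and the invariant quaternion algebra $D$ is ramified at every real place. A finite index subgroup $\Gamma$ of $\pi_1N$ is the image of a group of norm one elements of $D$; see \cite[Chapters 3 and 8]{MR}.

Since $\bar F\not\subset F$ there is $\sigma\in\Aut(\C)$ that is the identity on $F$ but not on $\bar F$. Then $\sigma\rho$ and $\rho$ have the same character, so they are conjugate. The embedding $x\mapsto\sigma(\bar x)$ of $F$ is not complex conjugation, by the choice of $\sigma$. It is not the inclusion either, because $\sigma(\bar x)=x=\sigma(x)$ forces $x$ to be real. Hence it is a real embedding. Since $D$ is ramified there, $\sigma\bar\rho$ is conjugate into $\operatorname{PSU}(2)$, and \ref{criterion} applies.
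\end{proof}

\begin{proof}[Proof of \ref{triality}]
By definition there is a simply connected group $\mathbf H$ of type $D_4$ over a number field $F\subset\R$, with $\mathbf H(\R)=\operatorname{Spin}(7,1)$, such that $\Aut(\C/F)$ permutes the three outer nodes of the Dynkin diagram transitively. A finite index subgroup of the fundamental group is the image of a cocompact lattice $\Lambda\subset\mathbf H(F)$.

Let $\omega_1$ be the highest weight of the vector representation, and let $\omega_3,\omega_4$ be those of the half-spin representations. Choose $\sigma\in\Aut(\C/F)$ taking the node of $\omega_1$ to that of $\omega_3$. Then $\sigma E_{j\omega_1}\cong E_{j\omega_3}$ as representations of $\mathbf H(F)$. The half-spin representations of $\operatorname{Spin}(7,1)$ are self-dual and are complex conjugates of each other, so the conjugate dual of $E_{j\omega_3}$ is $E_{j\omega_4}$. By \ref{vanish} and (\ref{galois}), $H^1(\Lambda;E_{j\omega_1})=0$ for all $j\ge1$.

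The complexified complements of $\so(7,1)$ in $\so(8,1)$ and in $\mathfrak{sl}_8\R$ are $E_{\omega_1}$ and $E_{2\omega_1}$. Finally $H^1(\Lambda;\so(7,1))=0$ by Calabi-Weil rigidity.
\end{proof}

We turn to the construction of convex structures, starting with a model for the representations of $\Z^2$ into $G=\SL(4,\R)$ that are close to a hyperbolic cusp. Other slices have been used for this purpose in \cite{BDL,Bal2}.

Write $z=x+iy$. Given $c,m\in\C$, let $\Acal_{c,m}$ be the quotient of $\R[x,y]$ by the real and imaginary parts of the relation
\begin{equation}\label{relation}
z^2=c\bar z+m.
\end{equation}
We identify this algebra with $\R^4$ using the basis $1,x,y,\nu$, where $\nu=z\bar z-|c|^2/2$. For $v\in\C$ set $\ell_v=\operatorname{Re}(\bar vz)$, and let $X_{c,m}(v)$ be multiplication by $\ell_v$. It has trace zero, so $\exp X_{c,m}$ is a homomorphism from $\C$ to $G$. For $\tau\notin\R$, define $\eta_{c,m,\tau}:\Z^2\to G$ to be its restriction to $\Z+\tau\Z$. The substitution $z=e^{i\theta}z'$ replaces $(c,m)$ by $(e^{-3i\theta}c,e^{-2i\theta}m)$, and we call this a {\em rotation}.

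Let $\beta(f,g)$ be the coefficient of $\nu$ in $fg$. It follows from (\ref{relation}) that $\beta(1,\nu)=\beta(z,\bar z)=1$, and that all other pairings among $1,z,\bar z,\nu$ are zero. Thus $\beta$ is independent of $(c,m)$. Let $P=\operatorname{diag}(1,-1,-1,1)$. The form $\langle f,g\rangle=\beta(Pf,g)$ is Lorentzian, and we use it to define $\SO(3,1)$.

Let $A\mapsto A^*$ be the involution of $G$ that takes a matrix to the inverse of its adjoint for this form; it represents projective duality. It splits the Lie algebra as $\g=\so(3,1)\oplus\vv$, with an {\em even} part of dimension $6$ and an {\em odd} part of dimension $9$. Multiplication operators are self-adjoint for $\beta$, and $P$ is an algebra isomorphism $\Acal_{c,m}\to\Acal_{-c,m}$ that negates $\ell_v$. Hence
\begin{equation}\label{duality}
(\eta_{c,m,\tau})^*=\eta_{-c,m,\tau}.
\end{equation}
In particular $\eta_{0,0,\tau}$ is a unipotent representation into $\SO(3,1)$. It is the holonomy of a hyperbolic cusp of modulus $\tau$.

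\begin{lemma}\label{slice}
\begin{enumerate}
\item At $(0,0,\tau)$, the derivative of $(c,m,\tau)\mapsto\eta_{c,m,\tau}$ is an isomorphism from $\C^3$ to $H^1(\Z^2;\g)$. The even and odd parts of $H^0(\Z^2;\g)$ have dimensions $2$ and $1$.
\item The operators $X_{c,m}(v)$ have a joint eigenvalue of multiplicity at least $3$ iff
\begin{equation}\label{typeone}
c=\xi^3/|\xi|^2,\qquad m=3\xi^2/4
\end{equation}
for some $\xi\in\C$, where $c=0$ if $\xi=0$. If $\xi\ne0$, the remaining eigenvalue is $\frac32\operatorname{Re}(\bar v\xi)$, and $\eta_{c,m,\tau}$ is the holonomy of a generalized cusp of type $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) An endomorphism of $\Acal_{0,0}$ that commutes with $x$ and $y$ is a multiplication. So $H^0$ is spanned by $x$ and $y$, which are even, and $\nu$, which is odd. By Poincar\'e duality $\dim H^1=6$, and it suffices to prove injectivity.

Let $A$ and $B$ be the logarithms of the images of the two generators. Multiplication by $z$ is $Z=2(\tau A-B)/(\tau-\bar\tau)$, and $Z^2-c\bar Z-m=0$. Suppose $(\dot c,\dot m,\dot\tau)$ gives a coboundary, so $\dot A=[Y,A]$ and $\dot B=[Y,B]$ for some $Y$. Differentiating the relation, and using $Z^2=0$ at the base point, gives
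$$\frac{2\dot\tau}{\tau-\bar\tau}Z\bar Z-\dot c\bar Z-\dot m=0.$$
Since $Z\bar Z$, $\bar Z$ and $1$ are independent, $\dot\tau=\dot c=\dot m=0$.

(2) If $c=0$, the four joint eigenvalues are distinct unless $m=0$. If $c\ne0$, then eliminating $\bar z$ gives
$$\Acal_{c,m}\otimes\C=\C[z]/(z^4-2mz^2-c|c|^2z+m^2-c^2\bar m).$$
If this quartic has a triple root $-\xi/2$, then the other root is $3\xi/2$, and comparing coefficients gives (\ref{typeone}).

Conversely assume (\ref{typeone}) with $\xi\ne0$. After a rotation $\xi=t$ is real. With $x'=x+t/2$ the relations are $x'y=0$ and $y^2=x'(x'-2t)$. So the algebra is $\R[y]/(y^3)\times\R$, with $x'=(-y^2/2t,\,2t)$ and $y=(y,0)$. Up to a scalar, $\exp(ax+by)$ is
$$\left(1+by+\Big(\frac{b^2}{2}-\frac{a}{2t}\Big)y^2,\ \ e^{2ta}\right).$$
The orbit of $1$ is therefore the surface $x_3=x_1^2/2-(\log x_2)/4t^2$, which is affinely equivalent to the one that defines type $1$.
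\end{proof}

\begin{lemma}[local model]\label{model}
Suppose $M$ has finite volume and $k$ cusps, and let $\rho_0:\pi_1M\to G$ be the hyperbolic holonomy. There is an integer $n$ and a real analytic map $\Psi(m,c,u)$, from a neighborhood of $0$ in $\C^k\times\C^k\times\R^{n-k}$ to $\R^n$, with the following properties.
\begin{enumerate}
\item $\Psi(m,-c,-u)=-\Psi(m,c,u)$.
\item The zeros of $\Psi$ parameterize, analytically and bijectively, the conjugacy classes of representations near $\rho_0$. On the $j$-th cusp the representation is conjugate to $\eta_{c_j,m_j,\tau_j}$, where $\tau_j$ and the conjugating matrix are analytic in $(m,c,u)$.
\item At the origin, the kernel of the derivative of $\Psi$ with respect to $(c,u)$ is $H^1(M;\vv)$, and restriction to $\partial M$ is projection to $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a cell structure on $M$ in which each boundary torus $T_j$ has one vertex, two edges and one face, and the interior has no vertices and one $3$-cell. If there are $e$ interior edges then there are $e+1$ interior faces, because $\chi(M,\partial M)=0$. A {\em connection} assigns an element of $G$ to each edge. Conjugacy classes of representations correspond to flat connections modulo the gauge group $G^k$. Represent $\rho_0$ by a connection with values in $\SO(3,1)$ that is some $\eta_{0,0,\tau}$ on each $T_j$. Write $C^i=C^i(M,\partial M;\g)$, and use the exponential map to identify nearby values on the interior edges with elements of $C^1$.

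Since $H^0(M;\g)=0$, the coboundary embeds $\bigoplus H^0(T_j;\g)$ in $C^1$. Choose a $*$-invariant complement $U=U^+\oplus U^-$. By \ref{slice}, $\dim U^+=6e-2k$ and $\dim U^-=9e-k$. Consider the connections that are $\eta_{c_j,m_j,\tau_j}$ on $T_j$ and are given by a point of $U$ on the interior edges. The gauge action maps $G^k\times\C^{3k}\times U$ to the variety of connections that are flat on $\partial M$. By \ref{slice}(1) its derivative is an isomorphism onto the Zariski tangent space, so it is a local analytic isomorphism. Since $\rho_0$ is absolutely irreducible, a gauge transformation between two flat connections near $\rho_0$ is close to $\pm1$. Hence each conjugacy class near $\rho_0$ occurs exactly once in our family.

The logarithms of the holonomies around the interior faces give a cochain $R\in C^2$. The $3$-cell gives an identity, which says that a certain product of conjugates of these holonomies and their inverses is trivial. The linearization of this identity in $R$ is the coboundary $C^2\to C^3$, which is onto because $H^3(M,\partial M;\g)\cong H_0(M;\g)=0$. Choose a $*$-invariant splitting $C^2=Z^2\oplus K$, where $Z^2$ is the space of cocycles. By the inverse function theorem, the only small solution of the identity with $R\in K$ is $R=0$. Thus a connection in the family is flat iff the $Z^2$-component $\Phi$ of $R$ vanishes.

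The map $\Phi:\C^{3k}\times U\to Z^2$ is $*$-equivariant, and the kernel of its derivative is $H^1(M;\g)$. By (\ref{duality}) the even variables are $m,\tau,u^+$ and the odd variables are $c,u^-$. The even and odd parts $\Phi^+$ and $\Phi^-$ have $6e$ and $9e$ components.

The derivative of $\Phi^+$ with respect to $(\tau,u^+)$ is a square matrix. A vector in its kernel is a class in $H^1(M;\so(3,1))$ that is trivial on the first generator of each cusp. Such a class is zero by infinitesimal rigidity of the complete structure \cite[Chapter 8]{Kap2}. So $\Phi^+=0$ can be solved uniquely for $(\tau,u^+)$ as an analytic function of $(m,c,u^-)$, and by uniqueness this function is even in $(c,u^-)$. Substituting it into $\Phi^-$ gives $\Psi$, with $n=9e$ and $u=u^-$.
\end{proof}

\begin{proof}[Proof of \ref{cusped}]
For each cusp substitute (\ref{typeone}) into $\Psi$, with a new variable $\xi_j\in\C$. Since $c$ is odd in $\xi$ and $m$ is even, the result is an odd, continuous, subanalytic map
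$$(\xi,u)\longmapsto\Psi(m(\xi),c(\xi),u)$$
from a neighborhood of $0$ in $\R^{n+k}$ to $\R^n$. By the Borsuk-Ulam theorem its zero set $S$ meets every small sphere about $0$ in every subspace of dimension $n+1$. If $S$ had dimension less than $k$ at $0$, its intersection with some small sphere would have dimension at most $k-2$, and a generic subspace of codimension $k-1$ would miss this intersection. So $S$ has dimension at least $k$ at $0$. By curve selection it contains an arc starting at $0$.

The map $\xi\mapsto(c,m)$ is injective, so distinct points of $S$ give distinct conjugacy classes. By \ref{slice}(2) each of them restricts on every end to the holonomy of a generalized cusp of type $0$ or $1$. The main theorem of \cite{CLT} says that a representation close enough to $\rho_0$, whose restriction to each end is the holonomy of a generalized cusp, is the holonomy of a properly convex structure on $M$ with such ends. In dimension $3$, ends of types $0$ and $1$ have finite volume \cite{BCL}.
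\end{proof}

For Dehn filling we use the parameters
\begin{equation}\label{tube}
c=te^{3i\theta},\qquad m=e^{2i\theta}\left(r^2+\tfrac34t^2\right),
\end{equation}
with $r,t,\theta$ real. When $r=0$ this is (\ref{typeone}) with $\xi=te^{i\theta}$.

\begin{lemma}[fillings are convex]\label{convex}
Suppose $M$ has one cusp, and consider a zero of $\Psi$ sufficiently close to the origin. Suppose it satisfies {\rm(\ref{tube})} with $r>0$, and
\begin{equation}\label{coefficient}
p+q\tau=2\pi i e^{i\theta}/r
\end{equation}
for some integers $p,q$. Then the representation is the holonomy of a strictly convex structure on $M(p,q)$. If $t\ne0$ this structure is not hyperbolic in any finite cover.
\end{lemma}
\begin{proof}
Given a projective manifold whose developing map lifts to an immersion of a cone into $\R^4$, call an invariant function $\phi$ on the cone a {\em potential} if $\phi(sf)=\phi(f)-\log s$ for $s>0$ and the Hessian of $\phi$ is positive definite. Koszul's theorem \cite{Kos} implies that a closed projective manifold with a potential is properly convex. Since $(p,q)$ is large, $M(p,q)$ is a hyperbolic orbifold \cite{Thu}, so it is finitely covered by a manifold with word hyperbolic fundamental group. Hence it suffices to construct a projective structure with a potential. We do this on the core and on the solid torus, and then combine the two.
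\\[\baselineskip]
$\bullet$ The core.\\
\indent At $c=m=0$, the universal cover of the cusp maps to the hyperboloid $\langle f,f\rangle=1$ by
\begin{equation}\label{dev}
(v,h)\longmapsto\exp(\ell_v+h\nu)/\sqrt{2h},\qquad v\in\C,\quad h\ge h_1.
\end{equation}
Fix $h_2>h_1$ and truncate $M$ at $h=h_2$. For a nearby representation, a partition of unity gives an equivariant map $\tilde M\to\R^4$ that is $C^\infty$-close to the hyperbolic one on a fundamental domain. We may arrange that on the collar $h_1\le h\le h_2$ it is (\ref{dev}), now computed in $\Acal_{c,m}$. This defines a projective structure on the core.

Let $\phi_0$ be the function that vanishes on this hypersurface and satisfies $\phi_0(sf)=\phi_0(f)-\log s$. In the hyperbolic case it is the potential $-\frac12\log\langle f,f\rangle$. By compactness it is still a potential.
\\[\baselineskip]
$\bullet$ The solid torus.\\
\indent After a rotation $\theta=0$. The relations are then $(2x+t)y=0$ and $x^2-y^2=tx+m$, with solutions
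$$(x,y)=(a_\pm,0),\quad a_\pm=t/2\pm\sqrt{r^2+t^2},\qquad\text{and}\qquad(x,y)=(-t/2,\pm ir).$$
Evaluation at these points identifies $\Acal_{c,m}$ with $\R\times\R\times\C$, with coordinates $(f_+,f_-,w)$. Since $r>0$ there is $b\in(0,1)$ with $ba_++(1-b)a_-=-t/2$. Define the concave function $g=f_+^bf_-^{1-b}$ on the region $f_\pm>0$. Using $a_\pm^2=ta_\pm+m$, at the point $\exp(\ell_v+h\nu)$ we find
\begin{equation}\label{invariants}
|w|/g=e^{-2r^2h},\qquad f_+f_-|w|^2=e^{t^2h}.
\end{equation}

Let $\mathcal T$ be the projectivization of $\{f_\pm>0,\ |w|\le e^{-2r^2h_1}g\}$. By (\ref{invariants}), the projectivization of (\ref{dev}) is the universal covering of the complement in $\mathcal T$ of the axis $w=0$. The deck group is generated by $v\mapsto v+2\pi i/r$, which is $(p,q)$ by (\ref{coefficient}). So the quotient of $\mathcal T$ by the peripheral holonomy is the solid torus orbifold with meridian $(p,q)$. Attaching it to the core along the collar gives a projective structure on $M(p,q)$.

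On the cone over $\mathcal T$ define
$$\phi_1=-\frac14\log\frac{f_+f_-(g^2-|w|^2)}{4r^2}.$$
The function $-\log(s^2-|w|^2)$ has positive definite Hessian on $s>|w|$ and decreases with $s$. Since $g$ is concave, $-\log(g^2-|w|^2)$ is convex, and its Hessian is positive on each vector with non-zero $w$-component. The terms $-\log f_\pm$ account for the remaining vectors. By (\ref{invariants}),
$$\phi_1(\exp(\ell_v+h\nu))=-\frac14\log\left(e^{t^2h}\,\frac{e^{4r^2h}-1}{4r^2}\right).$$
This is independent of $v$, so $\phi_1$ is invariant, and is therefore a potential.
\\[\baselineskip]
$\bullet$ The two potentials can be joined.\\
\indent As $(r,t)\to0$, the function $\phi_1-\phi_0$ converges uniformly on the collar to $\frac14\log h+\frac12\log2$. So after adding a constant to $\phi_1$, we have $\phi_1<\phi_0$ near $h=h_1$ and $\phi_1>\phi_0$ near $h=h_2$. Use $\phi_0$ below the collar, $\phi_1$ above it, and $\frac12(\phi_0+\phi_1+\psi(\phi_1-\phi_0))$ on it. Here $\psi$ is a smooth convex function that equals the absolute value outside a small interval. Since $|\psi'|\le1$, the Hessian is a convex combination of those of $\phi_0$ and $\phi_1$ plus a non-negative term. This is the required potential.
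\\[\baselineskip]
An element of the peripheral group that translates along the axis has eigenvalues of moduli $e^{sa_\pm}$ and $e^{-st/2}$, the last one twice, for some $s\ne0$. If $t\ne0$ the two middle moduli are not $1$, so no non-trivial power of this element is conjugate into $\SO(3,1)$.
\end{proof}

\begin{proof}[Proof of \ref{filling}]
By Poincar\'e duality the image of $H^1(M;\vv)$ in $H^1(\partial M;\vv)$ is a line. So rigidity rel boundary and \ref{model}(3) imply that $\Psi$ is a submersion in $(c,u)$, and that its zero set is parameterized by $m$ and one real linear coordinate $s$ of $c$. By oddness $c=s\gamma(m,s)$, with $\gamma$ analytic and non-zero. Replacing $s$ by $t=s|\gamma|$ gives
$$c=te^{i\omega(m,t)}$$
with $\omega$ real valued and analytic.

The solutions of $3\theta\equiv\omega(0,0)$ mod $\pi$ give three lines $ie^{i\theta}\R$ at angles of $\pi/3$. Let $\tau_0$ be the modulus of the cusp. If all three lines contained non-zero points of $\Z+\tau_0\Z$, then a rational linear relation among these points would show that $e^{2\pi i/3}$ is a ratio of two lattice vectors. Then $\tau_0\in\Q(\sqrt{-3})$, contrary to hypothesis. Choose $\theta_0$ for which the line is irrational. After possibly changing the sign of $t$ and the branch of $\omega$, we have $3\theta_0=\omega(0,0)$.

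By the implicit function theorem the equation
$$3\theta=\omega\left(e^{2i\theta}(r^2+\tfrac34t^2),\,t\right)$$
has an analytic solution $\theta(r,t)$ with $\theta(0,0)=\theta_0$. This gives a two-parameter family of representations satisfying (\ref{tube}). Define the non-zero vector $W(r,t)\in\R^2$ by $W_1+W_2\tau=2\pi ie^{i\theta}$, and let $\kappa(r,t)\in S^1$ be its direction.

We claim that $\kappa(0,t)$ is not constant. Consider the representations in a small ball about $\rho_0$ whose peripheral subgroup has a joint eigenvalue of multiplicity at least $3$. These form a semialgebraic set. Taking the remaining eigenvalue of each of the two peripheral generators maps it onto a semialgebraic set $\Sigma\subset\R^2$. By \ref{slice}(2), the conjugacy classes of these representations lie on three analytic arcs, namely the arcs $r=0$ for the three choices of line. Hence $\dim\Sigma\le1$, and $\Sigma$ lies in an algebraic curve.

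On our arc, \ref{slice}(2) shows that the point $(e_1,e_2)\in\Sigma$ is non-constant and satisfies $W_1\log e_1+W_2\log e_2=0$. If $\kappa(0,t)$ were constant, $\Sigma$ would contain an arc of the curve $e_2=e_1^{\,\alpha}$ with $\alpha$ irrational. No such arc lies in an algebraic curve, and this proves the claim.

Choose a small $t_0\ne0$ with $\partial\kappa/\partial t\ne0$ at $(0,t_0)$. Then $(r,t)\mapsto(r/|W|,\kappa)$ is a local diffeomorphism at $(0,t_0)$. So every sufficiently long vector $(p,q)$ with direction close to $\kappa(0,t_0)$ equals $W(r,t)/r$, for some small $r>0$ and some $t$ close to $t_0$. This is (\ref{coefficient}), and \ref{convex} completes the proof.
\end{proof}

It remains to find fillings to which both \ref{criterion} and \ref{filling} apply. From now on $M$ is the complement of the knot $5_2$. Ballas showed by a computation in \cite{Bal2} that $M$ is rigid rel boundary. The cusp field lies in the trace field, which is the cubic field of discriminant $-23$ \cite{MR}. Thus $M$ satisfies the hypotheses of \ref{filling}.

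This is a two-bridge knot of determinant $7$. We recall from Riley \cite{Ril} that its non-abelian representations into $\operatorname{PGL}(2,\C)$ are obtained by sending two meridional generators to
$$\begin{pmatrix}\mu&1\\0&1\end{pmatrix},\qquad\begin{pmatrix}\mu&0\\-\mu u&1\end{pmatrix},$$
where $u$ is a root of a monic cubic with coefficients in $\Z[\mu+\mu^{-1}]$. At $\mu=1$ the cubic defines the trace field, so it is irreducible over $\Q$ and has one real root. At $\mu=-1$ it has three distinct real roots, which give the dihedral representations.

Let $Y$ be the normalization of this curve in $\C^*\times\C$. It is defined over $\Q$, and $\mu:Y\to\C^*$ is a finite map of degree $3$. The longitude is upper triangular, and the ratio of its diagonal entries is a function $\lambda:Y\to\C^*$. Replacing $(\mu,u)$ by $(\mu^{-1},u)$ preserves the character and inverts $\lambda$. We need four facts.
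\begin{itemize}
\item[Y1] $Y$ is irreducible over $\C$, $\chi(Y)<0$, and $\mu$ is not a proper power.
\item[Y2] $\mu$ and $\lambda$ are multiplicatively independent modulo constants, and $(\mu,\lambda)$ maps $Y$ birationally onto a curve $Y_0\subset(\C^*)^2$.
\item[Y3] The group $S$ of translations of $(\C^*)^2$ that preserve $Y_0$ is finite, and contains no element $(1,b)$ with $b\ne1$.
\item[Y4] $Y$ contains an arc of unitary representations on which $\mu$ is not constant.
\end{itemize}

The discriminant of the cubic is real on $|\mu|=1$ and has opposite signs at $\mu=\pm1$. So it has a zero of odd order, and $\mu$ has a branch point. The cubic is irreducible over $\Q(\mu)$, so if it were reducible over $\C(\mu)$ it would split into conjugate linear factors, and there would be no branch point. If $\mu$ were a proper power, it would be the cube of a function of degree one, and again there would be no branch point. Together with the Riemann-Hurwitz formula this gives (Y1).

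At the hyperbolic structure $d\log\lambda/d\log\mu$ is the modulus of the cusp, which is not real. This gives independence. If $(\mu,\lambda)$ were not birational then, since $3$ is prime, $\lambda$ would be a rational function of $\mu$ with no zero or pole in $\C^*$, hence a monomial. This proves (Y2), and also shows that $S$ is finite. When $\mu=1$ the meridian is parabolic, so $\lambda=1$, and (Y3) follows.

Finally, near a dihedral point the root $u$ remains real for $|\mu|=1$. The characters are then real and close to an irreducible unitary character, so they are unitary. This is (Y4).

\begin{lemma}[large monodromy]\label{monodromy}
There is an integer $q_0>0$ such that, for all but finitely many coprime pairs $(p,q)$ with $q_0\mid q$, the function $g=\mu^p\lambda^q$ is a finite map $Y\to\C^*$ of some degree $d\ge5$ whose monodromy group contains the alternating group $A_d$.
\end{lemma}
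\begin{proof}
The units on $Y$ modulo constants form a free abelian group of finite rank. By (Y1) and (Y2) it has a basis in which $\mu=\mathbf e_1$ and $\lambda=j\mathbf e_1+l\mathbf e_2$ with $l>0$. Set $q_0=l\,|S|$. If $q_0\mid q$ then $p+qj$ and $ql$ are coprime, so $g$ is not a proper power.

The function $\mu$ has a zero or pole at every puncture of $Y$. Hence so does $g$, apart from finitely many $(p,q)$, and then $g$ is finite. By (Y2) its degree $d$ tends to infinity with $(p,q)$. By Riemann-Hurwitz the total ramification of $g$ is $|\chi(Y)|>0$. So the monodromy group contains a non-trivial permutation that moves at most $2|\chi(Y)|$ points. A theorem of Jordan \cite[\S3.3]{DM} says that a primitive group with such an element contains $A_d$, once $d$ is large compared with the number of points moved. It remains to prove primitivity.

If the group is imprimitive, then $g$ factors as $Y\to Y'\to\C^*$, where $Y'$ is smooth and both maps are finite of degree at least $2$. If $\chi(Y')=0$, the second map is unbranched and $g$ is a proper power, which we have excluded. So $\chi(Y')<0$, and $Y\to Y'$ has degree at most $|\chi(Y)|$.

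Let $C$ be the normalization of a component of $Y\times_{Y'}Y$ other than the diagonal. The functions
$$a(y,y')=\mu(y)/\mu(y'),\qquad b(y,y')=\lambda(y)/\lambda(y')$$
on $C$ have degrees bounded independently of $(p,q)$, and $a^pb^q=1$. Thus their divisors are $qD$ and $-pD$ for some divisor $D$. When $(p,q)$ is large this forces $D=0$, so $a$ and $b$ are constant and $(a,b)\in S$. The order of $S$ divides $q$ and is coprime to $p$, so $a=1$. Then $b=1$ by (Y3), which contradicts birationality.
\end{proof}

\begin{proof}[Proof of \ref{main}]
Along the arc of (Y4) we have $|\mu|=|\lambda|=1$. Let $A$ and $B$ be the changes in $\arg\mu$ and $\arg\lambda$ along a subarc, chosen so that $A\ne0$. Fix a coprime pair $(p,q)$ in the cone of \ref{filling} that satisfies the conclusion of \ref{monodromy} and has $|pA+qB|>2\pi$. Then $g=\mu^p\lambda^q$ takes every value in the unit circle at some unitary point of $Y$.

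Let $O_n=M(np,nq)$ and $\zeta_n=e^{2\pi i/n}$. For large $n$ the orbifold $O_n$ is hyperbolic, and its holonomy $\rho_n$ is given by a point $y_n=(\mu_n,u_n)$ of $Y$ with $g(y_n)=\zeta_n$ \cite{Thu}. The representation $\bar\rho_n$ is conjugate to the one given by $y_n'=(1/\bar\mu_n,\bar u_n)$, and $g(y_n')=\zeta_n$. These two points are distinct because $u_n$ converges to a non-real number. There is also a unitary point $y_n''$ with $g(y_n'')=\zeta_n$, and it is not $y_n$.

We use the following case of the cyclotomic irreducibility theorem of Dvornicich \& Zannier \cite{DZ}. Suppose $f\in\Q[s,T]$, and $f(s^j,T)$ is irreducible over $\bar\Q$ for every $j\ge1$. Then $f(\zeta,T)$ is irreducible over $\Q(\zeta)$ for all but finitely many roots of unity $\zeta$.

Apply this to a plane model of the curve of pairs $(y,y')$ with $y\ne y'$ and $g(y)=g(y')=s$. This curve is defined over $\Q$. Pulling back by $s\mapsto s^j$ replaces the monodromy group of $g$ by a normal subgroup with cyclic quotient. That subgroup still contains $A_d$, so it is transitive on ordered pairs of distinct points, and the hypothesis holds. It follows that for large $n$ the group $\Aut(\C/\Q(\zeta_n))$ is transitive on ordered pairs of distinct points of $g^{-1}(\zeta_n)$.

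Choose $\sigma$ with $\sigma y_n=y_n$ and $\sigma y_n'=y_n''$. Then $\sigma\rho_n=\rho_n$, and $\sigma\bar\rho_n$ is conjugate into $\operatorname{PSU}(2)$. Let $N_n$ be a manifold that finitely covers $O_n$. By \ref{criterion}, the hyperbolic structure is isolated in $\Bcal(N')$ for every finite cover $N'$ of $N_n$. By \ref{filling}, for large $n$ every such $N'$ also has a strictly convex structure that is not hyperbolic.

Finally, $\pi_1O_n$ contains a rotation through $2\pi/n$, so its invariant trace field contains $\cos(2\pi/n)$. The degrees of these fields are unbounded, hence the $N_n$ lie in infinitely many commensurability classes.
\end{proof}

\noindent
{\bf Remarks.} The hypothesis on the field in \ref{arithmetic} cannot be dropped, since an arithmetic manifold with an immersed totally geodesic surface has a finite cover that bends. The structures in \ref{cusped} cannot always be taken strictly convex: if $M$ is rigid rel boundary, then by \ref{model}(3) every non-trivial small deformation constructed there has an end of type $1$. We do not know whether every closed hyperbolic $3$-manifold has a finite cover with a non-hyperbolic convex structure. Theorem \ref{main} shows that rigidity of all finite covers does not rule this out.

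\end{document}
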